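\documentclass[11pt]{amsart}
\usepackage{fullpage, amsmath, amssymb}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bF{\mathbb{F}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cY{\mathcal{Y}}
\def\IC{{\rm IC}}
\def\CC{{\rm CC}}
\def\mS{{\rm SS}}
\def\Four{\mathfrak{F}}
\def\noi{\noindent}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{subs}[theorem]{ }

\begin{document}

\title{On the multiplicity problem for deformations of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiplicity problem for families asks whether a topologically trivial deformation of a complex singularity has constant multiplicity. We solve it for stratified deformations of cones, of any codimension and with any singular locus. If such a family is Whitney equisingular away from the vertex and topologically trivial, then it is Whitney equisingular at the vertex too. For families of isolated singularities it suffices that the nearby fiber be acyclic modulo 2.
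\end{abstract}

\maketitle

\section{Introduction}

This article concerns Zariski's multiplicity problem for families of singularities of arbitrary codimension. The model is the case of hypersurfaces, so we start there.

\begin{subs}{\bf The multiplicity problem for hypersurfaces.}
Zariski \cite{Za} asked whether the embedded topological type of a reduced hypersurface germ determines its multiplicity. A negative answer was recently given in \cite{OA}. For families of isolated singularities the answer is positive:
\end{subs}

\begin{thm}\label{thmCl}
Let $f_t$ be a family of isolated hypersurface singularities with constant Milnor number.

(i) (Gabri\`elov-Kushnirenko \cite{GK}) If $f_0$ is homogeneous, the multiplicity of $f_t$ is constant.

(ii) (Fern\'andez de Bobadilla-Pe\l ka \cite{FP}) The same holds for every $f_0$.
\end{thm}

\noi
The weighted homogeneous case is due to Greuel \cite{Gr} and O'Shea \cite{OS}. In (i) the family is even Whitney equisingular. This can fail when $f_0$ is only weighted homogeneous, by Brian\c{c}on-Speder \cite{BS}.

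\begin{subs}{\bf The multiplicity problem for cones.}
In higher codimension, topological triviality does not force the multiplicity to be constant. Counterexamples exist among space curves, see Buchweitz-Greuel \cite{BG}, and the special fiber can be weighted homogeneous, see \ref{exW}. So the part of Theorem \ref{thmCl} which can survive is (i). This is the problem we consider: is a topologically trivial deformation of a cone equimultiple?

It cannot be solved by computing the multiplicity from the topology of one fiber. Indeed, Birbrair-Fernandes-Sampaio-Verbitsky \cite{BFSV} found cones over smooth projective surfaces which have different degrees and are bi-Lipschitz homeomorphic. One has to show that a cone does not deform to a topological copy of itself of lower multiplicity.

Our first main result gives a positive answer for stratified families which are Whitney equisingular away from the vertex. When the special fiber is a cone,
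$$
\text{topologically trivial}\quad\Longleftrightarrow\quad\text{Whitney equisingular}\quad\Longrightarrow\quad\text{equimultiple}.
$$
In other words, the Thom-Mather isotopy theorem has a converse at cones. There is no restriction on the dimension, the codimension, or the singular locus.

Our second main result is for isolated singularities. Here Whitney equisingularity already follows if the nearby fiber has the homology of a point with coefficients in $\bF_2$. This is false for fields of every other characteristic.

The limits of tangent hyperplanes to the total space lie in the support of the microlocalization of its intersection complex. We show that this microlocalization is a simple perverse sheaf. By induction on the strata one reduces to the case when its generic rank is one. Over $\bF_2$ a local system of rank one is trivial, so the sheaf has a fundamental class. If Whitney's condition (a) fails, this class dies at nearby points of the parameter axis, which contradicts topological triviality. The hypotheses survive blowing up, and repeating the argument gives condition (b).
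\end{subs}

\begin{subs}{\bf Previous work.}
L\^e-Teissier \cite{LT} proved a converse to the isotopy theorem for arbitrary germs, assuming that the topology of all general linear sections is constant as well. We show that the sections are not needed for cones. For deformations of normal Gorenstein surface singularities with constant topological type, Laufer \cite{La} constructed weak simultaneous resolutions. Certain weighted homogeneous hypersurfaces which are singular along a line were treated by Eyral-Ruas \cite{ER}. For the metric version of Zariski's question see \cite{BFSV, Sam}. As far as we know, the problem above was open already for cones over smooth projective varieties.

Prill \cite{Pr} showed that a cone which is a topological manifold is linear. Related characterizations of linear spaces and of cones are due to Fujita \cite{Fu} and Huh \cite{Hu}, see Corollary \ref{corProj}. The use of the Fourier transform of perverse sheaves to relate vanishing cycles with dual varieties goes back to Brylinski \cite{Br}.
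\end{subs}

\begin{subs}{\bf The results in detail.}
Let $E=\bC^N$ and $W=E\times\bC$, with coordinates $(x,t)$. We identify $E$ with $\{t=0\}$ and set $T=\{x=0\}$. The fiber of a subset $S\subset W$ over $t$ is denoted by $S_t\subset E$. Analytic sets carry the reduced structure. A {\it cone} is a closed algebraic subset of a vector space which is invariant under scalar multiplication.
\end{subs}

\begin{defn}\label{defFam}
A {\it stratified family} is a germ of an analytic set $(X,0)\subset (W,0)$ with a finite analytic stratification by complex manifolds of pure dimension, such that $T$ is a stratum, $t$ is a submersion on every stratum, and Whitney's conditions (a) and (b) hold at all points other than the origin.

The family is {\it Whitney equisingular} if these conditions hold at the origin too. It is {\it topologically trivial} if there is a germ of a homeomorphism $X_0\times\bC\to X$ over $\bC$ which maps $S_0\times\bC$ onto $S$ for every stratum $S$.
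\end{defn}

\begin{defn}\label{defCon}
The special fiber $X_0$ is {\it conical} if its specialization to the tangent cone is Whitney equisingular. This means that there is a Whitney equisingular stratified family whose fiber over $s\neq 0$ is $s^{-1}X_0$, with strata $s^{-1}S_0$.
\end{defn}

If $X_0$ is a cone and its strata are invariant under $\bC^*$, the specialization is a product, so $X_0$ is conical.

We denote by $\IC_Y$ the intersection complex of $Y$ with coefficients in $\bF_2$, and by $\phi_t$ the vanishing cycle functor. For a constructible complex $\cK$ and small $t>0$ there is a generization map
\begin{equation}\label{eqGen}
H^*(\cK_0)\to H^*(\cK_{(0,t)}).
\end{equation}
We say that $\cK$ is {\it persistent} if this map is injective.

\begin{thm}\label{thmM}
Let $X$ be a stratified family with conical special fiber. The following are equivalent:

(i) $X$ is Whitney equisingular.

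(ii) $X$ is topologically trivial.

(iii) For every stratum $S$, the complex $\IC_{\overline S}$ is persistent and $\phi_t\IC_{\overline S}=0$.

\noi
If they hold, then $\mult_0(\overline S)_t$ is independent of $t$ for every stratum $S$.
\end{thm}

This applies, for instance, to deformations of the hypersurface defined by any reduced homogeneous polynomial.

A {\it family of isolated singularities} is a germ $X\subset W$ of pure dimension $n+1\ge 2$ containing $T$, such that $X\setminus T$ is smooth and $t$ is a submersion on it. It is a stratified family with strata $T$ and $X\setminus T$, since Whitney's conditions hold at general points of $T$. A germ is {\it ordinary} if its projectivized tangent cone is a smooth scheme. Cones over smooth projective varieties are ordinary. We write $B_\epsilon\subset E$ for the closed ball of radius $\epsilon$.

\begin{thm}\label{thmIso}
Let $X$ be a family of isolated singularities with $X_0$ ordinary. The following are equivalent:

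(i) $X$ is Whitney equisingular.

(ii) $X$ is topologically trivial.

(iii) $\widetilde H^*(X_t\cap B_\epsilon,\bF_2)=0$ for $0<|t|\ll\epsilon\ll 1$.

\noi
If they hold, then $\mult_0X_t$ is independent of $t$.
\end{thm}

\begin{cor}\label{corSm}
An ordinary germ of positive dimension which has a smoothing with $\bF_2$-acyclic Milnor fiber is smooth.
\end{cor}

\begin{cor}\label{corProj}
Let $V\subset\bP^N$ be an irreducible variety of positive dimension, smooth away from a point $q\in V$. Let $H\not\ni q$ be a hyperplane transversal to $V$. If $V\setminus H$ is $\bF_2$-acyclic, then $V$ is a cone with vertex $q$.
\end{cor}

For smooth $V$ and integral homology, this is the very ample case of the question studied in \cite{Fu}. For hypersurfaces, compare \cite{Hu}.

\begin{rmk}
The homeomorphism in Theorem \ref{thmM} must respect the strata, and the Whitney conditions away from the vertex are assumed. We do not treat non-isolated singularities without these hypotheses. Nor do we decide whether bi-Lipschitz trivial families with non-conical special fiber are equimultiple.
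\end{rmk}

\noi{\bf Organization.}
Section \ref{secCC} collects what we need on characteristic cycles and the Fourier transform. Section \ref{secAd} studies limits of tangent hyperplanes for a class of germs which is stable under blowing up. Theorem \ref{thmM} is proved in Section \ref{secSt}. Section \ref{secIso} contains the proofs of Theorem \ref{thmIso} and its corollaries, followed by examples.

\section{Characteristic cycles modulo 2}\label{secCC}

All complexes are bounded, complex constructible, and have coefficients in $\bF_2$. General references are \cite{KS, Sch}. The simple perverse sheaves are the complexes $\IC_Z(\cL)$, with $Z$ irreducible and $\cL$ an irreducible local system on a dense smooth open subset of $Z$. The complex $\IC_Y$ is a topological invariant of $Y$ by \cite{GM}. It is the direct sum of the intersection complexes of the irreducible components of $Y$.

We shift the functors $\psi_t$ and $\phi_t$ so that they preserve perversity. Thus $\phi_t\cK=0$ means that $\cK|_E[-1]\to\psi_t\cK$ is an isomorphism.

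\begin{subs}{\bf Characteristic subvarieties.}
Let $\cK$ be a perverse sheaf on a complex manifold $M$. We write its characteristic cycle as
$$
\CC(\cK)=\sum_S m_S(\cK)\,[T^*_SM],
$$
where $S$ runs over the irreducible closed subvarieties and $T_S^*M$ is the closure of the conormal bundle of $S_{reg}$. The integer $m_S(\cK)\ge 0$ is the dimension of the normal Morse group at a general point of $S$. We call $S$ {\it characteristic} for $\cK$ if $m_S(\cK)>0$.

The Morse groups of a perverse sheaf are concentrated in one degree, so the support of $\CC(\cK)$ is the microsupport $\mS(\cK)$. One has $m_Z(\IC_Z(\cL))={\rm rank}\,\cL$. The cycle $\CC(\cK)$ depends only on the Euler characteristics of the stalks. Hence the formulas for characteristic cycles quoted below are statements about constructible functions, and they hold for every field of coefficients.
\end{subs}

\begin{lemma}\label{lemTr}
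On an open subset of $W$, let $\IC_Y$ be constructible for a Whitney stratification to which $E$ is transversal. Then $\IC_Y|_E[-1]=\IC_{Y_0}$. This complex is constructible for the induced stratification. For a connected stratum $S$, its multiplicity along each component of $S_0$ equals the multiplicity of $\IC_Y$ along $S$.
\end{lemma}
\begin{proof}
For the first assertion see \cite[5.4.1]{GM}. The last one holds since a normal slice to $S_0$ in $E$ is a normal slice to $S$ in $W$.
\end{proof}

If $S\subset W$ is irreducible and $t$ is not constant on $S$, let $\Lambda_S\subset E\times E^*\times\bC$ be the {\it relative conormal space}. It is the closure of the set of $(x,\xi,t)$ such that $S$ is smooth over $\bC$ at $(x,t)$ and $\xi$ is conormal to $S_t$ at $x$. It is irreducible of dimension $N+1$. Its fiber over $t=0$ is an effective conic Lagrangian cycle $[\Lambda_S]_0$. This fiber maps onto $S_0$, so it contains $T^*_DE$ for every irreducible component $D$ of $S_0$.

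\begin{thm}\label{thmLim} (Ginsburg \cite{Gi}, Sabbah \cite{Sab}, see also \cite{BMM})
For a perverse sheaf $\cK$ on an open subset of $W$,
$$
\CC(\psi_t\cK)=\sum_S m_S(\cK)\,[\Lambda_S]_0,
$$
where the sum is over those $S$ on which $t$ is not constant.
\end{thm}

\begin{thm}\label{thmMa} (Massey \cite{Ma1, Ma2})
The closed support of $\phi_t\cK$ is the set of points of $E$ at which $dt\in\mS(\cK)$.
\end{thm}

\begin{lemma}\label{lemPhi}
Let $Y$ have pure dimension and no component contained in $E$. If $\psi_t\IC_Y\simeq\IC_{C}$ for some analytic set $C\subset E$, then $\phi_t\IC_Y=0$.
\end{lemma}
\begin{proof}
The sheaf $\IC_Y$ has no non-zero subobject or quotient supported in $E$. So the map ${\rm can}:\psi_t\IC_Y\to\phi_t\IC_Y$ is an epimorphism, and the map ${\rm var}$ in the other direction is a monomorphism. Up to sign, ${\rm var}\circ{\rm can}$ is the monodromy minus the identity. It vanishes, because the only automorphism of $\IC_C$ over $\bF_2$ is the identity.
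\end{proof}

\begin{subs}{\bf The Fourier transform.}\label{subF}
We write elements of $W^*$ as $(\xi,\tau)=\xi\,dx+\tau\,dt$. Let $\rho:W^*\to E^*$ be the restriction, $T^\perp=\{\tau=0\}$, and $e=(0,1)\in W$. The {\it dual} $D^\vee$ of an irreducible cone $D\subset W$ is the image of $T^*_DW\subset W\times W^*$ in $W^*$. One has $D^{\vee\vee}=D$.

The Fourier-Sato transform of a conic complex $\cP$ on $W$ is defined by pulling $\cP$ back to the closed set $\{{\rm Re}\langle w,\eta\rangle\le 0\}\subset W\times W^*$ and taking the direct image with proper supports to $W^*$. Let $\Four\cP$ be this transform shifted by $\dim W$. We use the same notation on $E$. The following facts are in \cite[\S 3.7, Theorem 5.5.5, \S 10.3]{KS} and \cite{Br}.

\smallskip
(F1) $\Four$ is an equivalence between the categories of conic perverse sheaves on $W$ and on $W^*$. Its inverse is $\Four$ composed with the antipodal map. In particular, $\Four$ preserves simple objects.

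(F2) $m_{D^\vee}(\Four\cP)=m_D(\cP)$. In particular, $\Supp\Four\cP$ is the projection of $\mS(\cP)$ to $W^*$.

(F3) $\Four(\cP|_E[-1])\simeq R\rho_!\Four\cP$. If $\Four\cP$ is supported in $T^\perp$, then $\cP$ is a pullback under the projection $W\to E$.
\end{subs}

The next lemma is the source of the obstruction to topological triviality.

\begin{lemma}\label{lemFund}
Let $\cP$ be a conic perverse sheaf on $W$ with $\Four\cP\simeq\IC_Z$ for an irreducible cone $Z$. If the generization map $H^*(\cP_0)\to H^*(\cP_e)$ is injective, then $Z\subset T^\perp$.
\end{lemma}
\begin{proof}
By (F1), $\cP$ is, up to a shift, the direct image with proper supports of the pullback of $\IC_Z$ to $\{{\rm Re}\langle w,\eta\rangle\ge 0\}$. The fiber of this set over $w=0$ is $W^*$. Its fiber over each point of the open ray through $e$ is $\{{\rm Re}\,\tau\ge 0\}$. Thus, up to a shift, the generization map is the restriction
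$$
H^*_c(W^*,\IC_Z)\to H_c^*(\{{\rm Re}\,\tau\ge 0\},\IC_Z).
$$
Let $d=\dim Z$. The support conditions for $\IC_Z$ give $H_c^k(Z_{sing},\IC_Z)=0$ for $k\ge d-1$. Therefore
$$
H^d_c(W^*,\IC_Z)=H_c^{2d}(Z_{reg},\bF_2)=\bF_2,
$$
and the generator comes from any non-empty open subset of $Z_{reg}$. If $Z\not\subset T^\perp$, then $Z_{reg}$ meets $\{{\rm Re}\,\tau<0\}$, since $Z$ is a complex cone. In that case the generator restricts to zero.
\end{proof}

\begin{subs}{\bf Specialization.}\label{subSp}
Let $\cK$ be a perverse sheaf near $0\in W$. Its specialization $\nu\cK$ at the origin is the nearby cycle sheaf, along $s=0$, of the pullback of $\cK[1]$ under $(w,s)\mapsto sw$. It is a conic perverse sheaf on $W$, see \cite{Ve} and \cite[\S 4.2, \S 10.3]{KS}. Its stalk at $0$ is $\cK_0$. The cohomology of its stalk at $e$ is the direct limit of the groups $H^*(\Omega,\cK)$ over the sets
\begin{equation}\label{eqOm}
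\Omega=\{\|x\|<\epsilon|t|,\ 0<|t|<\delta,\ |\arg t|<\epsilon\}.
\end{equation}
These sets contain $(0,t)$ for small $t>0$. So (\ref{eqGen}) factors as
\begin{equation}\label{eqFac}
H^*(\cK_0)=H^*((\nu\cK)_0)\to H^*((\nu\cK)_e)\to H^*(\cK_{(0,t)}).
\end{equation}
We identify $W^*$ with the cotangent space of $W$ at the origin.
\end{subs}

\begin{lemma}\label{lemSp}
Let $Z=\mS(\cK)\cap W^*$.

(a) $\Supp\Four\nu\cK=Z$.

(b) Let $S$ be a germ at the origin which is characteristic for $\cK$, and let $G$ be an irreducible component of its tangent cone. Then $m_G(\nu\cK)\ge m_S(\cK)$ and $G^\vee\subset T_S^*W\cap W^*$.

(c) If $dt\notin Z$, then $\phi_t\nu\cK=0$ and $(\nu\cK)|_E\simeq\nu(\cK|_E)$.
\end{lemma}
\begin{proof}
Theorem \ref{thmLim}, applied to the function $s$ on $W\times\bC$, gives
$$
\CC(\nu\cK)=\sum_Sm_S(\cK)\lim_{s\to 0}\,[T^*_{s^{-1}S}W].
$$
The limit belonging to $S$ contains $T_G^*W$. Its points are the limits of sequences $(w_i/s_i,\eta_i)$ with $(w_i,\eta_i)\in T^*_SW$ and $s_i\to 0$. For such a sequence $w_i\to 0$, so $\lim\eta_i\in T_S^*W\cap W^*$. Conversely, if $(0,\eta)\in T_S^*W$, the constant sequence shows that $(0,\eta)$ lies in the limit. This proves (b), and it proves (a) by (F2).

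Suppose $dt\notin Z$. We have just seen that $\mS(\nu\cK)\subset W\times Z$, so $\phi_t\nu\cK=0$. Moreover, $E$ is non-characteristic for $\cK$ at the origin. By \cite[Theorem 6.7.1]{KS}, the microlocalization of $\cK|_E$ at the origin is then, up to a shift, the direct image under $\rho$ of the microlocalization of $\cK$. By (F1) and (F3), this is the isomorphism in (c).
\end{proof}

\section{Limits of tangent hyperplanes}\label{secAd}

\begin{subs}{\bf Admissible germs.}
Let $Y\subset W$ be a germ at the origin of pure dimension $n+1$, with no component contained in $E$. Set
$$
Z(Y):=\mS(\IC_Y)\cap W^*.
$$
This cone contains all limits of tangent hyperplanes to $Y$ at the origin. Characteristic subvarieties of $\IC_Y$ are understood as irreducible germs at the origin.
\end{subs}

\begin{defn}\label{defAd}
Let $C\subset E$ be an irreducible cone of dimension $n\ge 1$. We say that $Y$ is {\it admissible with cone $C$} if:

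(A1) $\phi_t\IC_Y=0$ near the origin;

(A2) $\nu(\IC_Y|_E[-1])\simeq\IC_C$;

(A3) for every characteristic subvariety $D\neq\{0\}$ of $\IC_C$, there is a characteristic subvariety $Y_D$ of $\IC_Y$, of dimension $\dim D+1$, whose tangent cone contains $D$, and such that $m_{Y_D}(\IC_Y)\ge m_D(\IC_C)$.
\end{defn}

By Theorem \ref{thmMa}, (A1) implies that $dt\notin Z(Y)$. In particular, no characteristic subvariety of $\IC_Y$ is contained in $E$. The definition does not involve $T$, and it is invariant under the coordinate changes $(x,t)\mapsto(x-tp,t)$ with $p\in E$.

\begin{prop}\label{propTri}
Let $Y$ be admissible with cone $C$, and let $Z=Z(Y)$. Then $Z$ is irreducible, $\rho$ is finite on $Z$, and
$$
\Four\nu\IC_Y\simeq\IC_Z(\cL),\qquad R\rho_*\IC_Z(\cL)\simeq\Four\IC_C
$$
for an irreducible local system $\cL$. Moreover, at least one of the following holds:

(a) $\cL$ is the trivial local system of rank one.

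(b) $Z$ is a hyperplane.

(c) $Z\subset T_S^*W\cap W^*$ for a characteristic subvariety $S$ of $\IC_Y$ with $1<\dim S<\dim Y$.
\end{prop}
\begin{proof}
Let $\cP=\nu\IC_Y$ and $\cG=\Four\cP$. By Lemma \ref{lemSp} (a), the support of $\cG$ is $Z$. This cone does not contain $dt$, which spans the kernel of $\rho$. Hence $\rho$ is finite on $Z$. By Lemma \ref{lemSp} (c) and (A2),
\begin{equation}\label{eqPC}
\psi_t\cP\simeq\cP|_E[-1]\simeq\IC_C.
\end{equation}
So $R\rho_*\cG\simeq\Four\IC_C$ by (F3), and this sheaf is simple by (F1). Direct image under a finite map is exact on perverse sheaves and kills no non-zero object. Therefore $\cG$ is simple, which proves the first assertions.

Let $G=Z^\vee\subset W$. By (F2), $m_G(\cP)={\rm rank}\,\cL>0$. Since $dt\notin Z$, no characteristic subvariety of $\cP$ is contained in $E$. In particular $G\neq\{0\}$. If $G$ is a line, then (b) holds.

Assume $\dim G\ge 2$, and let $D$ be an irreducible component of $G\cap E$. Then $\dim D=\dim G-1\ge 1$. Theorem \ref{thmLim} and (\ref{eqPC}) give
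\begin{equation}\label{eqSum}
m_D(\IC_C)\ge\sum_{G'}m_{G'}(\cP),
\end{equation}
where $G'$ runs over the characteristic subvarieties of $\cP$ of dimension $\dim D+1$ which contain $D$. One of them is $G$. So $D$ is characteristic for $\IC_C$, and (A3) applies.

Let $G'$ be a component of the tangent cone of $Y_D$ which contains $D$. By Lemma \ref{lemSp} (b),
$$
m_{G'}(\cP)\ge m_{Y_D}(\IC_Y)\ge m_D(\IC_C).
$$
Thus the sum in (\ref{eqSum}) has a single term. We conclude that $G=G'$ and ${\rm rank}\,\cL=m_D(\IC_C)$.

If $D=C$, then $\cL$ has rank one, and it is trivial because $\bF_2^*=\{1\}$. This is (a). If $D\neq C$, then (c) holds with $S=Y_D$, by Lemma \ref{lemSp} (b).
\end{proof}

\begin{subs}{\bf Blowing up.}
For $k\ge 0$, let $Y^{(k)}$ be the germ at the origin of the closure of
$$
\{(x,t)\mid t\neq 0,\ (t^kx,t)\in Y\}.
$$
So $Y^{(1)}$ is the strict transform of $Y$ under the blowup of the origin, at the point determined by $T$, and $Y^{(k+1)}=(Y^{(k)})^{(1)}$. The map $(x,t)\mapsto(t^kx,t)$ is an isomorphism over $t\neq 0$. Hence the characteristic subvarieties of $\IC_{Y^{(k)}}$ not contained in $E$ are the components of the germs $S^{(k)}$, with $S$ characteristic for $\IC_Y$, and the multiplicities are the same.
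\end{subs}

\begin{prop}\label{propBl}
Let $Y$ be admissible with cone $C$, and suppose that $Z(Y)\subset T^\perp$. Then $Y^{(1)}$ is admissible with cone $C$, and $\psi_t\IC_{Y^{(1)}}\simeq\IC_C$. If $\IC_Y$ is persistent, so is $\IC_{Y^{(1)}}$.
\end{prop}
\begin{proof}
Let $\cP=\nu\IC_Y$. By (F3) and (\ref{eqPC}), $\cP$ is the pullback of $\IC_C[1]$ under $W\to E$.

Recall that $\cP$ is the nearby cycle sheaf along $s=0$ of the pullback of $\IC_Y[1]$ under $(x,u,s)\mapsto(sx,su)$. Near $u=1$ we use the coordinates $(x',t,u)=(x/u,su,u)$, in which this map is $(tx',t)$. So over $s\neq 0$ the pullback comes from $\IC_{Y^{(1)}}[1]$ by forgetting $u$. The functions $s$ and $t$ differ by a unit which has a logarithm. Since nearby cycles commute with smooth pullback,
$$
\psi_t\IC_{Y^{(1)}}\simeq\cP|_{E\times\{1\}}[-1]\simeq\IC_C.
$$
Lemma \ref{lemPhi} now gives (A1). Then $\IC_{Y^{(1)}}|_E[-1]\simeq\IC_C$. This sheaf is conic, so (A2) holds.

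For (A3), consider a component of the tangent cone of $Y_D$ which contains $D$. It is characteristic for $\cP$ by Lemma \ref{lemSp} (b). Hence it is invariant under translation by $T$, and by dimension it equals $D\times\bC$. It follows that some component of $Y_D^{(1)}$ contains the germ of $D$. This component is as required.

Finally, the first map in (\ref{eqFac}) is an isomorphism, since $\cP$ is constant along $T$. In the coordinates $(x',t)$, the sets (\ref{eqOm}) compute the stalk at the origin of the nearby cycles of $\IC_{Y^{(1)}}$. By (A1) for $Y^{(1)}$, the second map in (\ref{eqFac}) is therefore the generization map of $\IC_{Y^{(1)}}$. It is injective if the composition is.
\end{proof}

Next we show that Whitney's condition (a) on all the blowups implies condition (b).

\begin{lemma}\label{lemWh}
Suppose that $T\subset Y$ and that $Z(Y^{(k)})\subset T^\perp$ for all $k\ge 0$. Then the pair $(Y_{reg}\setminus T,T)$ satisfies Whitney's conditions (a) and (b) at the origin.
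\end{lemma}
\begin{proof}
Condition (a) follows from the case $k=0$. Given (a), condition (b) says that a limit of tangent hyperplanes at points $(x,t)$ contains the corresponding limit of the lines spanned by $(x,0)$. Suppose this fails. By curve selection there are a holomorphic arc $(x(r),t(r))$ through the origin, lying in $Y_{reg}\setminus(T\cup E)$ for $r\neq 0$, and holomorphic conormal vectors $(\xi(r),\tau(r))$ along it, such that
$$
t=r^\beta,\qquad x=r^\alpha v+O(r^{\alpha+1}),\qquad \kappa:=\langle\xi(0),v\rangle\neq 0.
$$
Put $b=\alpha/\beta>0$. The relation $\langle\xi,\dot x\rangle+\tau\dot t=0$ gives
$$
t\tau=-b\kappa r^\alpha+O(r^{\alpha+1}).
$$
Let $k\ge 0$ be the integer with $k<b\le k+1$. The arc $(x/t^k,t)$ lies in $Y^{(k)}$ and tends to the origin. A conormal vector to $Y^{(k)}$ along it is $(\xi,\tau')$, where
$$
\tau'=\frac{t\tau+k\langle\xi,x\rangle}{t^{k+1}}=(k-b)\kappa\,r^{\alpha-(k+1)\beta}(1+O(r)).
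$$
Here $k-b\neq 0$ and the exponent is at most zero. So the limit of the lines spanned by $(\xi,\tau')$ is not in $T^\perp$. This contradicts $Z(Y^{(k)})\subset T^\perp$.
\end{proof}

\begin{subs}{\bf Moving vertices.}
In case (b) of Proposition \ref{propTri}, the vertex of the cone may move away from $T$ to first order. We show that it then traces out a curve of singular points.
\end{subs}

\begin{prop}\label{propMov}
Let $Y$ be admissible with cone $C$, and suppose that $\Supp\Four\IC_C=E^*$. Suppose also that $\Lambda_S$ does not contain $\{0\}\times E^*\times\{0\}$, for every characteristic subvariety $S$ of $\IC_Y$ with $1<\dim S<\dim Y$. Then $\IC_Y$ has a characteristic subvariety of dimension one.
\end{prop}
\begin{proof}
{\it Step 1: A formal curve.} We construct $p_1,p_2,\ldots\in E$ with the following property. Let $\sigma_k(t)=p_1t+\dots+p_kt^k$, and let $Y^{[k]}$ be the germ at the origin of the closure of
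$$
\{(x,t)\mid t\neq 0,\ (\sigma_k(t)+t^kx,t)\in Y\}.
$$
Then $Y^{[k]}$ is admissible with cone $C$, and $\psi_t\IC_{Y^{[k]}}\simeq\IC_C$ for $k\ge 1$.

We start with $Y^{[0]}=Y$. Given $Y^{[k]}$, apply Proposition \ref{propTri} to it, and let $Z=Z(Y^{[k]})$. The map $Z\to E^*$ is finite and surjective. We claim that $Z$ is a hyperplane.

In case (c), every $\xi\in E^*$ is a limit of conormal vectors to the fibers of a characteristic subvariety of $\IC_{Y^{[k]}}$, at points with $t\neq 0$ tending to the origin. This subvariety comes from a characteristic subvariety $S$ of $\IC_Y$ with $1<\dim S<\dim Y$. The maps $x\mapsto\sigma_k(t)+t^kx$ preserve conormal directions in the fibers. So $\Lambda_S$ contains $\{0\}\times E^*\times\{0\}$, contrary to the hypothesis.

In case (a), the generic local system of $\Four\IC_C$ is the permutation local system of the cover $Z\to E^*$. It is irreducible and has a non-zero global section, so the cover has degree one. Since $E^*$ is normal, $Z$ is the graph of a regular function on $E^*$. This function is homogeneous of degree one, so it is linear. The claim follows.

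Since $dt\notin Z$, the hyperplane $Z$ is the annihilator of $(p_{k+1},1)$ for some $p_{k+1}\in E$. After the coordinate change $x\mapsto x-tp_{k+1}$ we have $Z=T^\perp$. Proposition \ref{propBl} shows that $Y^{[k+1]}$ has the required properties.

\smallskip
{\it Step 2: Convergence.} Let $\Lambda$ be the union of the spaces $\Lambda_S$ over all characteristic subvarieties $S$ of $\IC_Y$. Define $\Lambda^{[k]}$ in the same way for $Y^{[k]}$. Both have pure dimension $N+1$, and the map $(x,\xi,t)\mapsto(\sigma_k(t)+t^kx,\xi,t)$ sends $\Lambda^{[k]}$ into $\Lambda$.

For $k\ge 1$, the fiber of $\Lambda^{[k]}$ over $t=0$ is $\mS(\IC_C)$, by Theorem \ref{thmLim}. It contains $\{0\}\times E^*$ by (F2). Let $\xi\in E^*$ be such that $(0,\xi)$ lies on no component other than $\{0\}\times E^*$, either of $\mS(\IC_C)$ or of the fiber of $\Lambda$ over $t=0$. These components have dimension $N$, so such $\xi$ form a dense open set.

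The germ $\Gamma_\xi$ of $\Lambda\cap(E\times\{\xi\}\times\bC)$ at $(0,\xi,0)$ meets $\{t=0\}$ in at most one point, so it has dimension at most one. For $k\ge 1$, the analogous germ for $\Lambda^{[k]}$ is non-empty and is cut out by $N$ equations. It is therefore a curve, and $t$ is non-constant on each of its branches. Mapping it into $\Gamma_\xi$, we find a branch of $\Gamma_\xi$ along which
$$
x-\sigma_k(t)=o(t^k).
$$
One of the finitely many branches of $\Gamma_\xi$ has this property for infinitely many $k$. Its Puiseux expansion is then $\sigma(t)=\sum_kp_kt^k$. So $\sigma$ converges, and $(\sigma(t),\xi,t)\in\Lambda$ for small $t$.

The series $\sigma$ does not depend on $\xi$. Since $\Lambda$ is closed and analytic, it contains $(\sigma(t),\xi,t)$ for all $\xi\in E^*$ and all $t$ in a fixed disk. These points form a set of dimension $N+1$, hence a component of $\Lambda$. Thus the graph of $\sigma$ is characteristic for $\IC_Y$.
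\end{proof}

\section{Stratified families}\label{secSt}

A {\it branch} of a stratified family is an irreducible component of the germ at the origin of the closure of a stratum. If condition (iii) of Theorem \ref{thmM} holds, then it holds for $\IC_Y$ for every branch $Y$, since it passes to direct summands.

\begin{lemma}\label{lemBr}
Let $X$ be a stratified family with conical special fiber, satisfying condition (iii) of Theorem \ref{thmM}. Then every branch contains $T$. Every branch $Y\neq T$ is admissible, and the characteristic subvarieties of $\IC_Y$ are branches.
\end{lemma}
\begin{proof}
Let $Y$ be a branch and $\cK=\IC_Y$. The stalk $\cK_0$ is non-zero, so persistence gives $T\subset Y$. Assume $Y\neq T$, so that $\dim Y=n+1\ge 2$. Condition (A1) is part of the hypothesis. Away from the origin, $\cK$ is constructible for the given Whitney stratification. The origin itself is not characteristic, since $dt\notin Z(Y)$. So the characteristic subvarieties of $\cK$ are branches.

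We claim that $\cK|_E[-1]\simeq\IC_{Y_0}$. By (A1), the left-hand side is the self-dual perverse sheaf $\psi_t\cK$. It agrees with $\IC_{Y_0}$ away from the origin, by Lemma \ref{lemTr}. The support conditions for $\IC_Y$ give $H^{-1}(\cK_{(0,t)})=0$ for small $t\neq 0$. So $H^{-1}(\cK_0)=0$ by persistence. Hence $\cK|_E[-1]$ has no non-zero quotient supported at the origin, and by duality no such subobject. This proves the claim.

The number of components of $Y_0$ is now $\dim H^{-n-1}(\cK_0)=1$. Let $C$ be the tangent cone of $Y_0$, and let $\cY$ be the closure of $\{(x,s)\mid s\neq 0,\ sx\in Y_0\}$. It is a union of branches of the Whitney equisingular family in Definition \ref{defCon}. By the isotopy theorem, $\cY$ is topologically trivial along the axis. So $C$ is irreducible, and
$$
\nu\IC_{Y_0}=\psi_s\IC_{\cY}\simeq\IC_C.
$$
This is (A2).

Let $D\neq\{0\}$ be characteristic for $\IC_C$. Over $s\neq 0$, the sheaf $\IC_\cY$ is a smooth pullback of $\IC_{Y_0}[1]$. So Lemma \ref{lemTr}, applied to $\cY$, shows that $D$ is a component of the tangent cone of a characteristic subvariety $D'$ of $\IC_{Y_0}$, with the same multiplicity. Now apply Lemma \ref{lemTr} to $Y$ at a general point of $D'$, which is not the origin. It shows that $D'$ lies on a characteristic subvariety $Y_D$ of $\IC_Y$ of dimension $\dim D+1$, again with the same multiplicity. This is (A3).
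\end{proof}

\noi{\bf Proof of Theorem \ref{thmM}.}
The Thom-Mather isotopy theorem shows that (i) implies (ii). If (ii) holds, the trivialization identifies $\IC_{\overline S}$ with a pullback from $X_0$. This gives (iii).

Assume (iii). We prove by induction on $\dim Y$ that every branch $Y$ satisfies
\begin{equation}\label{eqInd}
Z(Y^{(k)})\subset T^\perp\quad\text{for all }k\ge 0.
\end{equation}
By Lemma \ref{lemWh}, this implies (i). By Lemma \ref{lemBr}, the only branch of dimension one is $T$, and for it (\ref{eqInd}) is clear. Let $Y\neq T$ be a branch. It is admissible with some cone $C$. By induction and Lemma \ref{lemWh}, the strata of dimension less than $\dim Y$ form a Whitney stratification, also at the origin.

\smallskip
{\it Step 1: If $\Supp\Four\IC_C=E^*$, then $T$ is characteristic for $\IC_Y$.} Let $S$ be a characteristic subvariety of $\IC_Y$ with $1<\dim S<\dim Y$. It is a branch. So $\IC_S$ is constructible for the Whitney stratification just mentioned, in which $T$ is a stratum. Lemma \ref{lemTr} and $\phi_t\IC_S=0$ give
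$$
m_{\{0\}}(\psi_t\IC_S)=m_T(\IC_S).
$$
If $\Lambda_S$ contained $\{0\}\times E^*\times\{0\}$, then by Theorem \ref{thmLim} the left-hand side would be at least $m_T(\IC_S)+1$. So the hypotheses of Proposition \ref{propMov} hold, and $\IC_Y$ has a characteristic subvariety of dimension one. This subvariety is a branch, so it is $T$.

\smallskip
{\it Step 2: Induction on $k$.} Suppose that $Y^{(k)}$ is admissible with cone $C$ and that $\IC_{Y^{(k)}}$ is persistent. This holds for $k=0$. We show that $Z=Z(Y^{(k)})$ is contained in $T^\perp$, by going through the cases of Proposition \ref{propTri}.

In case (a), the sheaf $\cP=\nu\IC_{Y^{(k)}}$ satisfies $\Four\cP\simeq\IC_Z$. The map $H^*(\cP_0)\to H^*(\cP_e)$ is injective, by persistence and (\ref{eqFac}). So $Z\subset T^\perp$ by Lemma \ref{lemFund}.

In case (b), $\Supp\Four\IC_C=\rho(Z)=E^*$. By Step 1, $T$ is characteristic for $\IC_Y$, hence for $\IC_{Y^{(k)}}$. So the hyperplane $Z$ contains $T^\perp$, and they are equal.

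In case (c), the subvariety $S$ is a component of $Y'^{(k)}$ for a branch $Y'$ with $\dim Y'<\dim Y$. So
$$
Z\subset T_S^*W\cap W^*\subset Z(Y'^{(k)})\subset T^\perp
$$
by the induction on dimension.

Proposition \ref{propBl} now shows that $Y^{(k+1)}$ is admissible with cone $C$ and that $\IC_{Y^{(k+1)}}$ is persistent. This proves (\ref{eqInd}), and hence (i).

\smallskip
{\it Step 3: Multiplicities.} Assume (i), and let $S$ be a stratum. By Hironaka \cite{Hi}, the multiplicity of $\overline S$ is constant along $T$. At a point $(0,t)$, the tangent hyperplanes to the tangent cone of $\overline S$ are limits of tangent hyperplanes to $S$. They contain $T$ by condition (a). So no component of the tangent cone lies in the kernel of $dt$. The fiber over $t$ is generically reduced, because $t$ is a submersion on the strata. Hence $\mult_0(\overline S)_t=\mult_{(0,t)}\overline S$, which is independent of $t$.
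$\hfill\Box$

\section{Isolated singularities}\label{secIso}

\begin{lemma}\label{lemOrd}
An ordinary germ $X_0$, stratified by the origin and its complement, is conical.
\end{lemma}
\begin{proof}
Let $C$ be the tangent cone. The exceptional divisor $\bP C$ of the blowup of $X_0$ at the origin is a smooth Cartier divisor. So the blowup is smooth along it. In local coordinates $(r,z)$ the blowup map is $x=r\,v(r,z)$, where $z\mapsto[v(0,z)]$ is a chart of $\bP C$. The specialization to the tangent cone is then parametrized by
$$
(r,z,s)\mapsto(r\,v(sr,z),s).
$$
For $r\neq 0$ it is smooth over the $s$-line. Its tangent space is spanned by the vectors $(v+sr\,\partial_rv,0)$, $(\partial_{z_i}v,0)$, and $(r^2\partial_rv,1)$. As $r\to 0$ this space tends to $T_vC\times\bC$, which contains both the axis and the limit $v$ of the secants. So Whitney's conditions hold.
\end{proof}

\noi{\bf Proof of Theorem \ref{thmIso}.}
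By Lemma \ref{lemOrd}, Theorem \ref{thmM} applies. If $X$ is topologically trivial, the constant sheaf has no vanishing cycles, which is (iii). It remains to show that (iii) implies condition (iii) of Theorem \ref{thmM} for $\IC_X$.

Let $F=X_t\cap B_\epsilon$. Let $F'=X_t\cap B_\delta$, with $\delta$ so small that $F'$ is a cone over the link $M_t$ of $(X_t,0)$. The closure $A$ of $F\setminus F'$ is a compact manifold. Its boundary consists of $M_t$ and a copy of the link $M_0$ of $X_0$. By excision and Poincar\'e-Lefschetz duality, with coefficients in $\bF_2$,
$$
H^*(A,M_t)=\widetilde H^*(F)=0,\qquad H^*(A,M_0)=0.
$$
The first equality shows that the restriction
\begin{equation}\label{eqIH}
IH^*(F)\to IH^*(F')=\bigoplus_{k<n}H^k(M_t)
\end{equation}
is an isomorphism. Both equalities together show that $IH^*(F)$ maps isomorphically onto $\bigoplus_{k<n}H^k(M_0)$.

Up to a shift, $IH^*(F)$ is the stalk cohomology of $\psi_t\IC_X$ at the origin, and $\psi_t\IC_X$ is constant of rank one on $X_0\setminus\{0\}$. Hence $\psi_t\IC_X\simeq\IC_{X_0}$, by Deligne's construction of the intersection complex. Lemma \ref{lemPhi} gives $\phi_t\IC_X=0$. The generization map of $\IC_X$ is then (\ref{eqIH}), so $\IC_X$ is persistent.
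$\hfill\Box$

\medskip
\noi{\bf Proof of Corollary \ref{corSm}.}
The Milnor fiber is connected, so the germ has pure dimension. After a finite base change, which does not change the Milnor fiber, the smoothing has a section. We choose coordinates in which this section is $T$. Theorem \ref{thmIso} gives $\mult_0X_0=\mult_0X_t=1$.
$\hfill\Box$

\medskip
\noi{\bf Proof of Corollary \ref{corProj}.}
Choose coordinates with $H=\{t=0\}$ and $q=[0:1]$. The affine cone $X\subset W$ over $V$ is a family of isolated singularities. Its special fiber is the cone over the smooth variety $V\cap H$. By homogeneity, $X_t\cap B_\epsilon$ is homotopy equivalent to $V\setminus H$. Theorem \ref{thmIso} gives $\mult_qV=\deg V$. So $V$ is a cone with vertex $q$.
$\hfill\Box$

\begin{subs}{\bf Other coefficients.}
Let $V\subset\bP^5$ be the Veronese surface. The complement of a smooth hyperplane section is the complement of a conic in $\bP^2$, which is homotopy equivalent to the real projective plane. So the cone over the rational normal quartic has a smoothing whose Milnor fiber is acyclic over every field of characteristic different from 2. Theorem \ref{thmIso} and both corollaries fail over all such fields.
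\end{subs}

\begin{subs}{\bf Several singular points.}
Let $V\subset\bP^3$ be a chain of three lines which spans $\bP^3$. The affine cone over $V$, sliced by a general linear form, deforms three concurrent lines to a contractible curve with two nodes. So acyclicity alone does not give equimultiplicity if the nearby fiber has more than one singular point.
\end{subs}

\begin{subs}{\bf Weighted cones.}\label{exW}
Let $X\subset\bC^4\times\bC$ be the image of
$$
(u,t)\mapsto(u^4+tu^3,\,u^5,\,u^6,\,u^7,\,t).
$$
This map is a homeomorphism onto $X$, and it is an embedding where $u\neq 0$. So $X$ is a topologically trivial family of isolated singularities. The special fiber is weighted homogeneous of multiplicity 4, and the other fibers have multiplicity 3. Thus Theorems \ref{thmM} and \ref{thmIso} do not extend to weighted cones.
\end{subs}

\end{document}
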